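\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{result}[lemma]{Result}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\B}{\mathfrak B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Banach representations of real algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify, up to Naimark equivalence, the irreducible admissible Banach representations of an arbitrary real linear algebraic group. Admissible means that the norm closure of the group algebra contains a nonzero operator of finite rank; no growth condition is imposed. We also prove that a completely irreducible representation is admissible if it has moderate growth, and always if the group is, for instance, complex, split or unipotent. For such groups this determines the whole non-unitary dual.
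\end{abstract}

\tableofcontents

\section{Introduction}

Consider first the three-dimensional Heisenberg group, acting on $C_c(\R)$ by translations and by multiplication with characters. The completion $L^2(\R)$ is the Schr\"odinger representation. The completion $L^2(\R,e^{|x|}dx)$ has exponential growth. The two are not isomorphic, but the identity of $C_c(\R)$ closes up to an injective intertwining operator, and one does not want to distinguish them. The non-unitary characters of the group, in contrast, are really new. Finally, the centre cannot act on a Banach space by a non-unitary character. Indeed, a central element of size $t$ is a product of about $\sqrt t$ elements of a fixed compact set, so its norm is at most $Ce^{c\sqrt t}$.

The general problem behind this example goes back to Godement \cite{God} and Fell \cite{Fe}: describe the completely irreducible Banach representations of a Lie group up to Naimark equivalence. For reductive groups it was solved by Harish-Chandra and Langlands. We treat it for real linear algebraic groups, whose unitary duals were reduced to the reductive case by Duflo \cite{Du}.

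A \textbf{Banach representation} $\pi$ of $G$ is a strongly continuous representation on a complex Banach space. It is \textbf{irreducible} if it is nonzero and has no nontrivial closed invariant subspace. It is \textbf{completely irreducible} if moreover the span of $\pi(G)$ is strongly dense in the algebra of bounded operators. Two representations are \textbf{Naimark equivalent} if they are intertwined by a closed injective operator with dense domain and dense range.

A general algebraic group has no large compact subgroup, so admissibility cannot be defined by multiplicities. Let $\B(\pi)$ be the norm closure of the operators $\pi(x)$, where $x$ is a compactly supported measure on $G$. We call an irreducible $\pi$ \textbf{admissible} if $\B(\pi)$ contains a nonzero operator of finite rank. For reductive groups this is the usual notion.

\subsection{Main results}

To a real linear algebraic group $G$ we attach an explicit tree of depth at most $\dim G$. It is built from orbits of subquotients of $G$ on spaces of unitary characters. Each leaf is a group which is locally the product of a reductive group and a Euclidean motion group.

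\begin{result}\label{r1}
Naimark equivalence is an equivalence relation on the irreducible admissible Banach representations of $G$. Its classes correspond bijectively to the pairs formed by a leaf and an irreducible Harish-Chandra module of that leaf, subject to a central character condition and a reality condition (see theorem \ref{class}).
\end{result}

Write $G=L\ltimes U$ with $L$ reductive and $U$ unipotent. We say that $G$ has \textbf{no rotations} if $L$ acts through a finite group on each quotient of $U/[U,U]$ on which it acts through a compact group. Examples are all complex groups, all groups with split Levi factor, unipotent groups, parabolic subgroups of reductive groups, and the Poincar\'e and Jacobi groups.

\begin{result}\label{r2}
A completely irreducible Banach representation of $G$ is admissible if it has moderate growth. If $G$ has no rotations, then every completely irreducible Banach representation is admissible (see theorem \ref{adm}).
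\end{result}

\begin{result}\label{r3}
Let $G$ be connected and without rotations. Every completely irreducible Banach representation of $G$ is Naimark equivalent to the product of a positive character and an irreducible representation of moderate growth. If $G$ is unipotent, the second factor can be taken unitary (see corollary \ref{twist}).
\end{result}

\subsection{The method}

We follow Mackey's method. A representation is localized over an orbit in the dual of an abelian normal subgroup $A$, and is replaced by its fibre. Without a growth condition there are three difficulties.

First, $\pi|_A$ can grow like $e^{c|a|^{1/r}}$, so Schwartz functions do not act. Gevrey functions do, but the direct estimate then gives a fibre of more than exponential growth, and the induction stops. Lemma \ref{growth} shows that for entire vectors, and for $A$ taken at the bottom of the lower central series, the distortion of $A$ exactly compensates for the growth of the adjoint action. So the fibre is again a Banach representation.

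Second, a representation could sit on an infinitesimal thickening of an orbit. Third, one must decide which non-unitary fibres occur. Both questions are settled by theorem \ref{real}, which says that certain annihilators are real ideals.

\subsection{Remarks}

\begin{remark}
For reductive groups see \cite{HC,Wa}. For Cartan motion groups see \cite{CD}, and \cite{GE} for a recent treatment of motion groups. Completely irreducible representations of nilpotent groups were already considered by Litvinov \cite{Li}. In the absence of a large compact subgroup, the general results of the present kind that we know restrict the growth. They concern tempered \cite{dC1} and uniformly bounded \cite{BBG} representations of nilpotent groups, and simple $L^1$-modules of exponential groups \cite{Po,LMM}.
\end{remark}

\begin{remark}
The closest earlier work is du Cloux's \cite{dC2}. It develops the Schwartz algebra of a real algebraic group and an imprimitivity theorem for smooth representations of moderate growth. The polynomial case of section \ref{red} is a variant of that theorem, and we claim no new method there.

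The tree is modelled on Duflo's induction \cite{Du}, and the use of pairs of spaces comes from \cite{Fe}. Lemmas \ref{orbit} and \ref{density} use Bruhat's analysis of distributions along an orbit \cite{Br}; for its semi-algebraic form see \cite{dC2,AG}. The Gaussian idempotent is von Neumann's. Entire vectors were studied by Goodman \cite{Goo}, and the functional calculus of section \ref{secreal} goes back to Dixmier \cite{Di}.
\end{remark}

\begin{remark}
Irreducibility alone does not imply admissibility, even for $SL_2(\R)$ \cite{So}. We do not know whether complete irreducibility always implies it for groups with rotations, when the growth is not moderate. Result \ref{r1} holds for these groups without any restriction on growth.
\end{remark}

\section{Preliminaries}

\subsection{Groups and distortion}

We work with almost linear Nash groups \cite{Sun}, that is, Nash groups having a Nash representation $\iota$ with finite kernel. This class contains the real linear algebraic groups and is closed under Nash subgroups, quotients and finite covers. Such a group is $G=L\ltimes U$ as above, and every reductive subgroup is conjugate into $L$. An element of $\f g$ is \textbf{nilpotent} if it is tangent to a unipotent subgroup.

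Put $\|g\|=\max(\|\iota(g)\|,\|\iota(g)^{-1}\|)$. Every continuous semi-algebraic function on $G$ is bounded by some $C\|g\|^N$ \cite[2.6.2]{BCR}. \textbf{Moderate growth} means a bound of this form. Let $|g|$ be one plus the word length with respect to a compact symmetric generating neighbourhood of $1$. Every Banach representation is bounded by some $e^{c|g|}$. The constants $C,c,N$ may change from line to line.

Let $\f u=F^1\supset F^2\supset\cdots$ be the lower central series. Call $Y\in\f u$ \textbf{contracted} if $\Ad(g)Y=\tau Y$ for some $g\in G$ and $0<\tau<1$. The contracted vectors span a $G$-stable ideal $\f u_e$. Hyperbolic elements of $L$ act trivially on $\f u/\f u_e$, so $L$ acts there through a compact group. Hence $G$ acts by affine isometries on the vector group $U/U_e[U,U]$, with $U$ acting by translations. We denote this homomorphism to a Euclidean group by $p_G$. The group $G$ has no rotations if and only if $[\f l,\f u]\subset\f u_e$.

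\begin{lemma}[Distortion]\label{dist}
\begin{enumerate}
\item For $Y\in F^r$ we have $|\exp Y|\le C(1+|Y|)^{1/r}$.
\item Let $D$ be unipotent, with its own word length $|\cdot|_D$, and let $Y_1,\dots,Y_q$ generate $\f d$. Every $d\in D$ is a product of a bounded number of elements $\exp tY_i$ with $|t|\le C|d|_D$.
\item For $g\in LU_e$ we have $|g|\le C\log(2+\|g\|)$.
\item If $Y$ is nilpotent and $dp_G(Y)=0$, then $|\exp tY|\le C(1+|t|)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 2 are the standard description of balls in nilpotent groups, see \cite{Gu}. Part 3 holds on $L$ by the Cartan decomposition. For contracted $Y$ we have $\exp tY=g^{-n}\exp(t\tau^nY)g^n$, so part 2 gives it on $U_e$.

In part 4, the $\f l$-component $Y_1$ of $Y$ is nilpotent, so it centralizes $\f u/\f u_e$. Moreover $Y\equiv Y_1+Y_2 \bmod \f u_e$ with $Y_2\in F^2$. Thus $\exp tY=\exp(tY_1)\exp(tY_2)u(t)$, where $u(t)\in U_e$ and $\|u(t)\|$ grows polynomially. Now apply parts 1 and 3.
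\end{proof}

Suppose that $U_e=1$. Let $L_1$ be the kernel of the action of $L$ on $\f u$. As $L/L_1$ is compact, there is a compact connected normal subgroup $K_c\subset L$ with $\f l=\f l_1\oplus\f k_c$. Then $K_cU$ is normal in $G$, and $\f g$ is the direct product of $\f l_1$ and $\f k_c+\f u$.

\subsection{Banach pairs}

\begin{definition}
A \textbf{pair} $\pi$ consists of Banach representations $(\pi,E)$ and $(\pi',E')$ with a bounded, nondegenerate, invariant bilinear form on $E\times E'$. Its \textbf{coefficients} are the functions $m_{v,v'}(g)=\la\pi(g)v,v'\ra$. The pair is \textbf{irreducible} if $E\ne0$ and $v\otimes v'\mapsto m_{v,v'}$ is injective on the algebraic tensor product $E\otimes E'$. Two irreducible pairs are \textbf{related} if they have a common nonzero coefficient.
\end{definition}

An \textbf{operator} between pairs is a bounded operator $T$ with a bounded transpose $T^t$. Its norm is the larger of the two norms. We define $\B(\pi)$ and admissibility using this norm, and put $\rho_\pi(g)=\max(\|\pi(g)\|,\|\pi(g^{-1})\|)$.

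A Banach representation gives a pair, with $E'$ the space of strongly continuous vectors in $E^*$. The algebra $\B(\pi)$ is unchanged. A completely irreducible representation gives an irreducible pair.

\begin{lemma}\label{basic}
Let $\pi$ be an irreducible pair.
\begin{enumerate}
\item If $T_1$ is a nonzero operator from $\pi$ and $T_2$ a nonzero operator to $\pi$, then $T_1\pi(g)T_2\neq0$ for some $g$.
\item The $G$-invariant elements of $\cU(\f g_\C)$ act on smooth vectors by scalars.
\item If $\pi$ is admissible, then $\B(\pi)$ contains an operator of rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 holds since $m_{v,v'}\ne0$ for nonzero $v,v'$. For invariant $z$ we have $m_{zv,v'}=m_{v,z^tv'}$, so $zv\otimes v'=v\otimes z^tv'$. This gives part 2. Let $y=\sum v_i\otimes v_i'\in\B(\pi)$ be written with the least number of terms. The functions $m_{v_j,v_i'}$ are linearly independent. So $y\pi(x)y=v_1\otimes v_1'$ for a suitable finitely supported measure $x$.
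\end{proof}

\begin{lemma}\label{naimark}
An irreducible admissible Banach representation is completely irreducible. Two completely irreducible Banach representations are Naimark equivalent if and only if their pairs are related.
\end{lemma}

\begin{proof}
If $y\in\B(\pi)$ is nonzero of finite rank, then $y\B(\pi)$ acts irreducibly on $yE$. By Burnside's theorem $\B(\pi)$ contains some $v\otimes\xi\neq0$. It then contains $E\otimes\xi\B(\pi)$. This is strongly dense, since $\xi\B(\pi)$ separates points.

A closed intertwiner $T$ gives $\xi(\pi_2(g)Tv)=(T^*\xi)(\pi_1(g)v)$, and a convolution makes the two functionals strongly continuous. Conversely, let $m_{v_1,v_1'}=m_{v_2,v_2'}\ne0$. Every $(u_1,u_2)$ in the closed span of the orbit of $(v_1,v_2)$ satisfies $m_{u_1,v_1'}=m_{u_2,v_2'}$. So this span is the graph of a Naimark equivalence.
\end{proof}

\section{The parameters}

\subsection{Stages and steps}

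\begin{definition}
A \textbf{stage} is a quadruple $(G,\Gamma,\chi,p)$. Here $\Gamma\subset G$ is a central subgroup whose identity component $Z$ is unipotent of dimension at most 1, and $\chi$ is a unitary character of $\Gamma$ with $d\chi$ injective on $\f z$. Further, $p$ is a Nash homomorphism from $G$ to the isometry group of some $\R^d$, trivial on $Z$. We put $D=U\cap\ker p$. A pair of the stage is a pair for $G$ with $\Gamma$ acting on $E$ by $\chi$.
\end{definition}

Since $p(U)$ consists of translations, $D$ contains $ZU_e[U,U]$. There are two ways to pass from a stage to new stages, called its \textbf{children}.

\textbf{Abelian step.} Let $A$ be a connected abelian normal subgroup with $Z\subsetneq A\subset D$. Let $X$ be the affine space of unitary characters of $A$ that extend $\chi|_Z$. In each $G$-orbit $O\subset X$ choose a point $x_0$. Let $H$ be its stabilizer and $A_0=\exp\ker dx_0$. The child attached to $O$ is $(H/A_0,\Gamma A/A_0,\chi x_0,p)$.

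\textbf{Heisenberg step.} Let $N\subset U$ be a connected normal subgroup of $G$ which is a Heisenberg group with centre $Z$. Choose a complement $\f w$ to $\f z$ in $\f n$, and let $H$ be its stabilizer. Then $G=NH$ and $N\cap H=Z$. Let $\widetilde H$ be the pullback to $H$ of the metaplectic cover of $Sp(\f w)$. The only child is $(\widetilde H,\Gamma\times\{\pm1\},\chi\otimes\operatorname{sgn},p)$.

Both steps decrease $\dim G/Z$.

\subsection{The tree}

Let $\f c$ be the centre of $\f u$ and $m$ its nilpotency class. The following rules select one step at each stage.

\begin{description}
\item[R1.] Suppose $U_e\ne1$. Let $\f n_1/\f z$ be the space of $U$-invariants in $(\f u_e+\f z)/\f z$. It is nonzero. If the centre of $N_1$ is $Z$, take the Heisenberg step along $N_1$. Otherwise take the abelian step along the centre of $N_1$.
\item[R2.] Suppose $U_e=1$, $m\ge2$ and $F^m\ne\f z$. Take the abelian step with $\f a=\f z+F^m$.
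\item[R3.] Suppose $U_e=1$, $m\ge3$ and $F^m=\f z$. Take the abelian step in which $\f a/\f z$ is an $L$-stable complement to $(\f c\cap F^{m-1})/\f z$ in $F^{m-1}/\f z$.
\item[R4.] Suppose $U_e=1$, $m=2$ and $F^2=\f z$. Take the Heisenberg step in which $\f n/\f z$ is an $L$-stable complement to $\f c/\f z$ in $\f u/\f z$, chosen so that $\f d=(\f d\cap\f n)+(\f d\cap\f c)$.
\end{description}

In the remaining case $U_e=1$ and $U$ is abelian. Such a stage is a \textbf{leaf}.

In R2, $G$ acts on $X$ through a compact group. In R3, $\f a$ is abelian because $2m-2>m$, and $U$ acts on $X$ transitively by translations. In R4, $H\cap U=\exp\f c$, and $dp(\f n)\cap dp(\f c)=0$. In R2--R4 the group $H$ contains $L_1$, so its unipotent radical is $H\cap U$, and the child again has $U_e=1$.

\begin{definition}
The \textbf{tree of $G$} is obtained from the root $(G,1,1,p_G)$ by applying these rules. All choices are fixed once and for all.
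\end{definition}

\subsection{Leaves}

Consider a leaf, and let $K\subset L$ be a maximal compact subgroup. A Harish-Chandra module is a $(\f g,K)$-module with finite $K$-multiplicities. Let $\mathbb O(V)\subset\f u_\C^*$ be the zero set of the annihilator of $V$ in $\cU(\f u_\C)$.

\begin{definition}
A \textbf{parameter} of $G$ is a leaf of its tree together with an isomorphism class of irreducible Harish-Chandra modules $V$ of that leaf, such that $\Gamma$ acts by $\chi$ and some $\lambda\in\mathbb O(V)$ is purely imaginary on $\f d$.
\end{definition}

At any stage, let $|p(g)|$ be the distance by which $p(g)$ moves the origin. We call $\pi$ \textbf{$p$-moderate} if $\rho_\pi(g)\le C\|g\|^Ne^{c|p(g)|}$. The next proposition is classical in substance.

\begin{proposition}\label{leaf}
Consider a leaf.
\begin{enumerate}
\item Every irreducible pair is admissible, and its $K$-finite vectors form an irreducible Harish-Chandra module. Two such pairs are related if and only if these modules are isomorphic.
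\item If $V$ is an irreducible Harish-Chandra module, then $\mathbb O(V)$ is one closed $K_\C$-orbit.
\item If some $\lambda\in\mathbb O(V)$ is imaginary on $\f d$, then $V$ comes from an irreducible $p$-moderate Hilbert representation. If $\lambda$ is imaginary on $\f u$, one can take $c=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The centre of $\cU(\f l_{1,\C})$ and the algebra $\cU(\f u_\C)^{K_c}$ are finite over their $G$-invariants. By lemma \ref{basic} they act through finite-dimensional quotients. Let $v\neq0$ be smooth and $K$-finite, and let $V$ be the $(\f g,K)$-module it generates. It has finite multiplicities, by Harish-Chandra's finiteness theorem for $\f l_1$ \cite[\S3.4]{Wa} and Hilbert's finiteness theorem for $\f k_c+\f u$.

The vector $v$ is killed by a polynomial in a Laplacian of $\f g$, so all $m_{v,v'}$ are analytic. If $v'$ kills $V$, then $m_{v,v'}$ vanishes to infinite order along $K$, and so $v'=0$. Thus $V$ is weakly dense. Its isotypic components are finite-dimensional, so they are those of $E$. Since $v$ was arbitrary, $V$ is irreducible. The isotypic projections have finite rank and lie in $\B(\pi)$.

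A common coefficient can be made $K$-finite on both sides, and then the modules are isomorphic. The converse follows from analyticity.

2. As a $(\f g,K^0)$-module, $V$ is a finite sum of $K$-conjugate irreducible modules $V_1\otimes V_2$. Here $V_1$ belongs to $L_1^0$ and $V_2$ to $K_cU$. The module $V_2$ is finitely generated over $\cU(\f u_\C)$. Let $J$ be the ideal of a closed orbit in its support. By Nakayama's lemma $JV_2\ne V_2$, so $JV_2=0$.

3. The fibre of $V$ at $\lambda$ is a nonzero finite sum of modules $V_1$. Realize one of them in a Hilbert representation $\tau$ of $L_1^0$, using the subquotient theorem. We have $G=KL_1^0U$. By Frobenius reciprocity, $V$ embeds in the representation induced from $\tau\otimes e^\lambda$, realized on $L^2$-sections over $K$. This has finite $K$-multiplicities, so the closure of $V$ is an irreducible subrepresentation. The bound holds because $\tau$ has moderate growth and $\operatorname{Re}\lambda$ factors through $dp$.
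\end{proof}

\begin{remark}
Taking the fibre at $\lambda$ identifies the modules with a given orbit with the irreducible modules of the reductive pair that stabilizes $\lambda$. So the parameters reduce to the Langlands classification. We will not use this.
\end{remark}

\section{Reduction along a step}\label{red}

\subsection{Functional calculus}

Fix an abelian step and a pair $\pi$. We will work in one of two cases. In each we fix a class $\cD$ of compactly supported test functions, a normal subgroup $S\subset G$, and a $G$-stable Fr\'echet space $\cV\subset E$. The space $\cV'\subset E'$ is defined in the same way.

\textbf{Polynomial case.} Here $\rho_\pi(a)\le C(1+|a|)^N$ on the vector group $A$. We take $\cD=C_c^\infty$ and $S=G$, and $\cV$ is the space of smooth vectors.

\textbf{Gevrey case.} Here the step is R2 or R3, and we put $r=m$ or $r=m-1$ respectively. Then $r\ge2$, and lemma \ref{dist} gives
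\begin{equation}\label{growthA}
\rho_\pi(a)\le Ce^{c|a|^{1/r}}\qquad(a\in A).
\end{equation}
The class $\cD$ is defined by the bounds $\|\partial^\alpha f\|\le C^{n+1}n^{3n/2}$ for $|\alpha|=n$. We take $S=K_cU$. The space $\cV$ consists of the \textbf{entire vectors}, those whose $S$-orbit map extends holomorphically to $S_\C$. It has the topology of locally uniform convergence.

In this section $|a|$ denotes a Euclidean norm on $A$. In both cases $\cD$ admits partitions of unity and Hadamard's lemma. It is stable under products, analytic changes of variables and integration along fibres. The $S$-orbits in $X$ are open in the $G$-orbits.

For $F\in\cD(X,E)$ put
$$\check F(a)=\int_XF(x)\overline{x(a)}\,dx,\qquad \Lambda(F)=\int_{A/Z}\pi(a)\check F(a)\,da,$$
with dual Haar measures. The integral converges, since in the Gevrey case $\check F$ decays like $e^{-\varepsilon|a|^{2/3}}$ on $A/Z$. For scalar $f$ define $f(\pi)v=\Lambda(fv)$. Then $f(\pi)\in\B(\pi)$, and
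\begin{equation}\label{cov}
\Lambda(fF)=\Lambda(f(\pi)F),\qquad \pi(g)\Lambda(F)=\Lambda\big(x\mapsto\pi(g)F(g^{-1}x)\big).
\end{equation}
The operators $f(\pi)$ have no common kernel. Indeed, if all translates of $f$ kill $v$, then the integrable function $\check f(a)\pi(a)v$ has zero Fourier transform.

An orbit $O\subset X$ is semi-algebraic, hence locally closed. It is a closed submanifold of the open set $X_O=X\setminus(\overline O\setminus O)$.

\begin{definition}
The pair $\pi$ is \textbf{concentrated on $O$} if $f(\pi)=0$ for every $f\in\cD(X_O)$ vanishing on $O$, but not for every $f\in\cD(X_O)$.
\end{definition}

The support of $f\mapsto f(\pi)$ is then $\overline O$, so $O$ is unique. By Hadamard's lemma and (\ref{cov}), $\Lambda(F)$ depends only on $F|_O$ for $F\in\cD(X_O,E)$. We regard $\Lambda$ as defined on $\cD(O,E)$.

\begin{lemma}\label{orbit}
In the polynomial case every irreducible pair is concentrated on an orbit.
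\end{lemma}

\begin{proof}
The support $\Sigma$ of $f\mapsto f(\pi)$ is closed, nonempty and $G$-stable. By lemma \ref{basic} and (\ref{cov}), every nonempty open subset of $\Sigma$ has a dense saturation. By Baire's theorem $\Sigma$ contains a dense orbit $O$.

Let $J$ be the algebra of the $f(\pi)$ with $f\in\cD(X_O)$ and $f|_O=0$. The distribution $f\mapsto f(\pi)$ has finite order, so it kills functions vanishing to high order on $\Sigma$. Hence $J$ is nilpotent. It is normalized by $G$, so $J=0$ by lemma \ref{basic}.
\end{proof}

\subsection{The reduction theorem}

\begin{theorem}[Reduction]\label{reduction}
Fix a step. If it is abelian, fix one of the two cases, and consider only pairs that fall under it and are concentrated on an orbit. To every irreducible pair $\pi$ one can attach an irreducible pair $\sigma=(W,W')$ of the corresponding child, with the following properties.
\begin{enumerate}
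\item $\sigma$ is admissible if and only if $\pi$ is.
\item $\pi_1$ and $\pi_2$ are related if and only if they lead to the same child and $\sigma_1$ and $\sigma_2$ are related.
\item For a Heisenberg step, and in the polynomial case, $\rho_\sigma(h)\le C\rho_\pi(h)\|h\|^N$.
\end{enumerate}
\end{theorem}

By lemma \ref{basic}, part 1 will follow once we find nonzero operators $Q:E\to W$ and $R:W\to E$ with
\begin{equation}\label{morita}
Q\,\B(\pi)\,R\subset\B(\sigma),\qquad R\,\B(\sigma)\,Q\subset\B(\pi).
\end{equation}

\begin{proof}[Proof for a Heisenberg step]
Let $\omega$ be the unitary Weil representation of $N\rtimes\widetilde H$ with central character $\chi|_Z$ on $N$, and let $\gamma$ be a Gaussian unit vector. Put $\psi(g)=(\omega(g)\gamma\,|\,\gamma)$. For $h\in\widetilde H$ we have $|\psi(h)|\ge C^{-1}\|h\|^{-N}$, by the Gaussian integral formula \cite[Chapter 4]{Fo}.

For $\xi,\eta$ in the orbit of $\gamma$ put
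$$P_{\xi,\eta}=\int_{N/Z}(\xi\,|\,\omega(n)\eta)\,\pi(n)\,dn\in\B(\pi).$$
The integral converges because its kernel has Gaussian decay. With a suitable Haar measure, the orthogonality relations give $P_{\xi,\eta}P_{\xi',\eta'}=(\xi'|\eta)P_{\xi,\eta'}$. Also $\pi(n)P_{\xi,\eta}=P_{\omega(n)\xi,\eta}$ and $\pi(h)P_{\xi,\eta}=P_{\omega(h)\xi,\omega(h)\eta}\pi(h)$.

The idempotent $P=P_{\gamma,\gamma}$ is nonzero. Indeed, its $N$-conjugates are the values of the Fourier transform of its integrand. Put $W=PE$, $W'=P^tE'$ and $\sigma(h)=P_{\gamma,\omega(h)\gamma}\pi(h)$. The relations above show that $\sigma$ is multiplicative, that $\sigma(1)=P$, and that
\begin{equation}\label{heis}
P\pi(nh)P=\psi(nh)\,\sigma(h).
\end{equation}
This gives the strong continuity and irreducibility of $\sigma$, and part 3. It also gives (\ref{morita}), with $Q=P$ and $R$ the inclusion.

By (\ref{heis}), a common coefficient of $\sigma_1,\sigma_2$ yields one of $\pi_1,\pi_2$. Conversely, the function $h\mapsto\la\sigma(h)\pi(g_1)v,\pi'(g_2)v'\ra$ is a coefficient of $\sigma$ which is determined by $m_{v,v'}$. If $m_{v,v'}\neq0$, it is nonzero for suitable $g_1,g_2$.
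\end{proof}

The proof for an abelian step occupies the rest of this section. From now on $\pi$ is irreducible and concentrated on $O=Gx_0$.

\subsection{The fibre pairing}

Let $T=E\widehat\otimes E'$ be the projective tensor product, with the diagonal action and the contraction $\operatorname{tr}$. For $\Phi\in\cD(X_O,T)$ and $F'\in\cD(X_O,E')$ put
$$\Lambda_2(\Phi)=\int_{A/Z}\operatorname{tr}\big((\pi(a)\otimes1)\check\Phi(a)\big)\,da,\qquad \Lambda'(F')=\int_{A/Z}\pi'(a^{-1})\check F'(a)\,da.$$
As before, both depend only on the restriction to $O$. The functional $\Lambda_2$ is $G$-invariant. By the convolution theorem,
$$\la\Lambda(F),\Lambda'(F')\ra=\Lambda_2(F\otimes F'),\qquad\la v,\Lambda'(F')\ra=\Lambda_2(v\otimes F').$$

\begin{lemma}\label{density}
For $v\in\cV$ and $v'\in\cV'$, the functional $f\mapsto\la f(\pi)v,v'\ra$ on $\cD(O)$ is given by a continuous density $\beta(v,v')$. It depends continuously and $G$-equivariantly on $(v,v')$. If $F:O\to\cV$ and $F':O\to\cV'$ are continuous and $F\otimes F'\in\cD(O,T)$, then
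$$\Lambda_2(F\otimes F')=\int_{y\in O}\beta(F(y),F'(y))(y).$$
\end{lemma}

\begin{proof}
Fix $\kappa\in\cD(S)$ of integral 1, and a positive analytic density $dy$ on $O$. By invariance,
$$\Lambda_2(\Phi)=\Lambda_2\Big(x\mapsto\int_S\kappa(g)\,g^{-1}\Phi(gx)\,dg\Big).$$
The map $(g,x)\mapsto(x,gx)$ is an analytic submersion $S\times O\to O\times O$. So we can write $\kappa(g)dg=d\kappa_{x,y}(g)\,dy$, with $\kappa_{x,y}$ carried by $\{g:gx=y\}$.

The function $\Psi_y(x)=\int g^{-1}(v\otimes v')\,d\kappa_{x,y}(g)$ lies in $\cD(O,T)$. It depends continuously on $(y,v,v')$, with locally uniform bounds and support. Put $\beta(v,v')(y)=\Lambda_2(\Psi_y)dy$. The last formula of the lemma now follows from Fubini's theorem. Taking $F=fv$ and $F'=v'$ gives the first statement. Equivariance then follows from (\ref{cov}).
\end{proof}

Fix a neighbourhood $\Omega$ of $x_0$ in $O$ and an analytic map $s:\Omega\to S$ with $s(x)x_0=x$ and $s(x_0)=1$. In R3 we take $s$ with values in $U$. Fix a positive density $\nu(x_0)$ at $x_0$, and put $\nu(x)=s(x)_*\nu(x_0)$. Fix a real function $\varphi\in\cD(\Omega)$ of small support with $\int\varphi^2\nu=1$. These choices do not depend on $\pi$.

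Define $B(v,v')=\beta(v,v')(x_0)/\nu(x_0)$. This form is nonzero, and $B(\pi(a)v,v')=x_0(a)B(v,v')$ for $a\in A$. For $h\in H$ we have $B(\pi(h)v,\pi'(h)v')=\delta(h)B(v,v')$, where $\delta$ is a Jacobian character, of moderate growth. We let $H$ act on $\cV$ by $\pi$ and on $\cV'$ by $\delta^{-1}\pi'$. Then $B$ is invariant. Put
$$\Theta v=\Lambda\big(x\mapsto\varphi(x)\pi(s(x))v\big),\qquad\Theta'v'=\Lambda'\big(x\mapsto\varphi(x)\pi'(s(x))v'\big).$$
By (\ref{cov}) and lemma \ref{density},
\begin{equation}\label{ind}
\la\pi(g)\Theta v,\Theta'v'\ra=\int_HB(hv,v')\,d\theta_g(h).
\end{equation}
Here $\theta_g$ is the image of the measure $\varphi(g^{-1}x)\varphi(x)\nu(x)$ under $x\mapsto s(x)^{-1}gs(g^{-1}x)$. We have $\theta_1=\delta_1$, the unit mass at $1$. The measures $\theta_g$ have bounded total variation, and $\theta_g$ is supported in $\Omega_1g\Omega_1$ for a fixed compact set $\Omega_1$. In the same way,
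\begin{equation}\label{half}
\la v,\Theta'v'\ra=B(\pi(\eta)v,v'),\qquad\la\Theta v,v'\ra=B(v,\pi'(\eta)v'),
\end{equation}
where $\eta$ is the image of $\varphi\nu$ under $x\mapsto s(x)^{-1}$.

\subsection{Growth of the fibre}

\begin{lemma}[Main estimate]\label{growth}
There is a continuous seminorm $q$ on $\cV$ such that
$$\|\Theta(hv)\|\le\rho(h)q(v)\qquad(h\in H,\ v\in\cV).$$
Here $\rho(h)=\rho_\pi(h)\|h\|^N$ in the polynomial case, and $\rho(h)=e^{C|h|}$ in the Gevrey case, with $|h|$ the word length in $G$. The same holds for $\Theta'$.
\end{lemma}

\begin{proof}
Extend $s$ analytically, and $\varphi$ in the class $\cD$, to a neighbourhood of $x_0$ in $X$. Put $F(x)=\varphi(x)\pi(s(x)h)v$.

In the polynomial case $\|\Lambda(F)\|$ is bounded by a fixed $C^n$-norm of $F$. The estimate follows from $\pi(u)\pi(h)v=\pi(h)\pi(\Ad(h^{-1})u)v$ for $u\in\cU(\f g)$. We now treat the Gevrey case.

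\emph{Step 1. The ideal $F^m$ acts by bounded operators.} In R3 it acts by scalars. In R2 the orbit $O$ is compact. If $f=1$ near $O$, then every $f_1(\pi)$ kills the range of $1-f(\pi)$, so $f(\pi)=1$. Hence $\pi(a)=(x(a)f)(\pi)$ is norm continuous in $a$.

\emph{Step 2. The adjoint action.} Put $F^0=\f s$. The group $G$ acts on each $F^i/F^{i+1}$ through a compact group. So $\Ad(h^{-1})$ is a product of at most $|h|$ bounded block triangular matrices with isometric diagonal blocks. Its norm on $F^i/F^{j+1}$ is therefore at most $C|h|^{j-i}$.

Let $\zeta\in F^0_\C$ in R2, and $\zeta\in F^1_\C$ in R3. In both situations we obtain
$$\Ad(h^{-1})\zeta=b+Y,\quad b\in F^m_\C,\quad|b|\le C|h|^r|\zeta|,\quad|Y|\le C|h|^{r-1}|\zeta|.$$

\emph{Step 3. Derivatives of $F$.} Suppose $|\zeta|\le|h|^{1-r}$. Then $Y$ is bounded. Since $F^m$ is an abelian ideal, $\exp(b+Y)=\exp(b')\exp Y$ with $b'=\int_0^1e^{t\operatorname{ad}Y}b\,dt$, and $|b'|\le C|h|$. By step 1,
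$$\|\pi(\exp\zeta)\pi(h)v\|=\|\pi(h)\pi(\exp b')\pi(\exp Y)v\|\le M:=e^{C|h|}q(v).$$
For small complex $\xi$ we have $s(x+\xi)=s(x)\exp\zeta$ with $|\zeta|\le C|\xi|$. So $x\mapsto\pi(s(x)h)v$ is holomorphic and bounded by $CM$ on polydiscs of radius $C^{-1}|h|^{1-r}$. The Cauchy estimates and the Leibniz rule give
$$\|\partial^\alpha F\|\le MC^{n+1}\big(n^{3/2}+n|h|^{r-1}\big)^n\qquad(|\alpha|=n).$$

\emph{Step 4. The integral.} Represent $A/Z$ by a complement to $Z$. Integration by parts gives, for every $n\ge0$,
$$\|\check F(a)\|\le CM\left(\frac{C(n^{3/2}+n|h|^{r-1})}{|a|}\right)^n.$$
Suppose $|a|^{1/r}\ge C_1|h|$ with $C_1\ge1$, and take $n=\lceil|a|^{1/r}\rceil$. Since $r\ge2$ and $|h|\ge1$, the fraction is at most $C(C_1^{-1/2}+C_1^{-1})$. For large $C_1$ this is less than $e^{-c-1}$, with $c$ from (\ref{growthA}). So this region contributes at most $CM$ to $\Lambda(F)$. On the remaining region take $n=0$. By (\ref{growthA}) its contribution is at most $e^{C|h|}M$.
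\end{proof}

\subsection{Proof for an abelian step}

The weight $\rho$ is symmetric and submultiplicative. Complete $\cV$ in the seminorm $\sup_{h}\|\Theta(hv)\|/\rho(h)$, and $\cV'$ similarly. These seminorms are continuous by lemma \ref{growth}. So $H$ acts strongly continuously on the completions, with norms at most $\rho$.

The maps $\Theta,\Theta'$ extend to the completions. So does $B$, because $B(v,v')=\la\Theta v,\Theta'v'\ra$. Formula (\ref{ind}) remains true. Let $W$ and $W'$ be the quotients of the completions by the kernels of $B$, and write $[v]$ for the class of $v$. We get a pair $\sigma$ on which $\Gamma A$ acts by $\chi x_0$. Part 3 holds by construction.

\emph{Irreducibility.} By (\ref{ind}) and the irreducibility of $\pi$, the maps $\Theta,\Theta'$ vanish on the kernels of $B$. They are injective on $W,W'$, since they preserve the pairing. If $\sum m_{w_i,w_i'}=0$, then (\ref{ind}) gives $\sum\Theta w_i\otimes\Theta'w_i'=0$. Hence $\sum w_i\otimes w_i'=0$.

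\emph{Part 1.} Let $k$ be a kernel from lemma \ref{kernel} in the appendix. Put
$$Qu=[\pi(\eta*k)u],\qquad R=\pi(k)\Theta.$$
By (\ref{half}) these have the bounded transposes $Q^t=\pi'(k)\Theta'$ and $R^tu'=[\pi'(\eta*k)u']$. When $k$ is close to $\delta_1$ we have $QR\ne0$.

Let $x$ be a compactly supported measure on $G$. By (\ref{ind}), $Q\pi(x)R=\sigma(\theta)$ with $\theta=\int\theta_g\,d(k*x*k)(g)$. Since $\int\rho\,d|\theta|<\infty$, this operator lies in $\B(\sigma)$.

Let $x$ be a compactly supported measure on $H$. Then $R\sigma(x)Q=\pi(k)\Lambda(F)$, where $F(y)=\varphi(y)\pi(s(y))\pi(x*\eta*k)$. By lemma \ref{kernel}, and since $S$ is normal, $F$ is a test function with values in $\B(\pi)$. The integral $\Lambda(F)$ converges in $\B(\pi)$. Passing to norm limits gives (\ref{morita}).

\emph{Part 2.} The measures $\theta_g$ do not depend on $\pi$. So (\ref{ind}) turns a common coefficient of $\sigma_1,\sigma_2$, nonzero at $1$, into a common nonzero coefficient of $\pi_1,\pi_2$.

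Conversely, let $m_{v,v'}\ne0$. We have $f(\pi)=0$ if and only if $\la f(\pi)\pi(g_1)v,\pi'(g_2)v'\ra=0$ for all $g_1,g_2$. So $m_{v,v'}$ determines $O$. Translating and convolving with $k$ on both sides, we can arrange that $v\in\cV$, $v'\in\cV'$ and $B(v,v')\ne0$. These operations preserve the equality of two coefficients. Finally, $B(hv,v')$ is determined by the function $a\mapsto m_{v,v'}(ah)$. \qed

\section{Real annihilators}\label{secreal}

Equip $\cU(\f d_\C)$ with the antilinear anti-involution given by $Y^*=-Y$ on $\f d$. A two-sided ideal $I$ is \textbf{real} if $\sum u_i^*u_i\in I$ implies that all $u_i\in I$. We write $\Ann_{\f d}\pi$ for the annihilator in $\cU(\f d_\C)$ of the smooth vectors of $\pi$. By duality it kills all $D$-smooth vectors, and it can be tested on any dense subspace of them.

If $\f d$ is abelian, a real ideal is the vanishing ideal of a subset of $i\f d^*$. This is the real Nullstellensatz \cite[4.1.4]{BCR}.

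\subsection{The reality theorem}

\begin{theorem}\label{real}
Suppose $U_e=1$, and let $D\subset U$ be any connected normal subgroup of $G$. Let $\pi$ be an admissible irreducible pair with $\rho_\pi(d)\le Ce^{c|d|_D^{1/2}}$ on $D$. Then $\Ann_{\f d}\pi$ is real.
\end{theorem}

We will use the following facts about the algebra $\mathcal A=L^1(D,e^{c|d|_D^{1/2}})$.

\begin{theorem}\label{fgllm}
\begin{enumerate}
\item $\mathcal A$ is symmetric. Hence every primitive ideal is the kernel of an irreducible unitary representation of $D$.
\item Every proper closed two-sided ideal of $\mathcal A$ lies in such a kernel.
\item For $f=f^*\in C_c(D)$ we have $\|e^{itf}\|\le Ce^{C|t|^\alpha}$ for $t\in\R$, with some $\alpha<1$.
\end{enumerate}
\end{theorem}

These are proved in \cite{FGLLM} for sub-exponential weights on groups of polynomial growth. For the second sentence of part 1 see \cite[\S4.7]{Ri}.

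\begin{proof}[Proof of theorem \ref{real}]
Let $I=\Ann_{\f d}\pi$, and let $J$ be the smallest real ideal containing it. Both are $G$-stable. Suppose $J\ne I$. As $U$ acts locally unipotently, there is a nonzero finite-dimensional $G$-stable subspace $\mathcal Y\subset(J/I)^U$. The group $G$ acts on $\mathcal Y$ through a compact group. The elements of $\mathcal Y$ commute with $\pi(D)$, and with each other, on $D$-smooth vectors. Let $\mathcal J$ be the kernel of $\pi$ in $\mathcal A$.

\emph{Step 1. A local unit.} Choose an irreducible unitary representation $\tau$ killing $\mathcal J$, and $f=f^*\in C_c^\infty(D)$ with $\tau(f)\neq0$. By theorem \ref{fgllm}, compactly supported functions $\phi$ in a suitable Gevrey class operate on $f$ by $\phi(f)=\int\widehat\phi(t)e^{itf}dt$. Choose $\phi,\phi_1$ vanishing near 0, with $\phi(\tau(f))\ne0$ and $\phi_1\phi=\phi$.

Put $k=\phi(f)$ and $k_1=\phi_1(f)$. Then $k_1*k=k$ and $\pi(k)\ne0$. Both elements lie in $f*\mathcal A$, so $u*k$ and $u*k_1$ lie in $\mathcal A$ for all $u\in\cU(\f d_\C)$.

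\emph{Step 2. Small products.} If a unitary representation kills $\mathcal J$, its annihilator is a real ideal containing $I$, so it contains $J$. By theorem \ref{fgllm}, for $y\in J$ the element $y*k_1$ lies in the radical of $\mathcal A/\mathcal J$. Thus the operators $y\pi(k_1)$, $y\in\mathcal Y$, form a finite-dimensional space of commuting quasinilpotent operators. For $y_1,\dots,y_n$ in a bounded subset of $\mathcal Y$ and any $\varepsilon>0$, we get
$$\|y_1\cdots y_n\pi(k)\|=\|y_1\pi(k_1)\cdots y_n\pi(k_1)\,\pi(k)\|\le C_\varepsilon\varepsilon^n.$$

\emph{Step 3. The contradiction.} The $D$-smooth vectors killed by $\mathcal Y$ form a $G$-stable space orthogonal to a nonzero vector $y^tv'$. So this space is zero. Hence $T=y\pi(k)\ne0$ for some $y\in\mathcal Y$. With $y_j=\Ad(g_1\cdots g_{j-1})y$ we have
$$T\pi(g_1)\cdots T\pi(g_n)=y_1\cdots y_n\pi(k)\cdot\pi(g_1)\pi(k)\pi(g_2)\cdots\pi(k)\pi(g_n).$$
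By step 2, $T\pi(x)$ is quasinilpotent for every compactly supported measure $x$ on $G$.

On the other hand, lemma \ref{basic} gives $b\in\B(\pi)$ of rank one such that $Tb$ has a nonzero eigenvalue. A nonzero isolated point of the spectrum cannot appear in a norm limit of quasinilpotent operators. This is a contradiction.
\end{proof}

\begin{corollary}\label{conc}
For every abelian step given by R1--R3, an admissible irreducible pair is concentrated on an orbit. Here R1 is treated as the polynomial case, and R2, R3 as the Gevrey case.
\end{corollary}

\begin{proof}
In R1 we have $A\subset ZU_e$, so lemmas \ref{dist} and \ref{orbit} apply. In R3 the space $X$ is one orbit.

In R2 apply the theorem to $A$. Then $\Ann_{\f a}\pi$ is the vanishing ideal of a nonempty $G$-stable subset $O\subset X$. Invariant polynomials act by scalars and separate the orbits of a compact group, so $O$ is one orbit. It is a homogeneous, hence nonsingular, real algebraic set. So a test function vanishing on $O$ is a finite sum $\sum q_if_i$, with $f_i\in\cD(X)$ and polynomials $q_i$ vanishing on $O$. Such a sum acts by zero.
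\end{proof}

\subsection{Descent of reality}

We return to the notation $D=U\cap\ker p$.

\begin{proposition}\label{descent}
Let $\sigma$ be the reduction of $\pi$ along R2, R3 or R4. If $\Ann_{\f d}\pi$ is real, so is the corresponding annihilator of $\sigma$.
\end{proposition}

\begin{proof}
Put $\f d'=\f d\cap\f h$. It is a $G$-stable ideal, and it centralizes $\f a$ (respectively $\f n$). The ideal $I=\Ann_{\f d'}\pi$ is real. It suffices to show that $I'=\Ann_{\f d'}\sigma$ is real.

In R4, $\sigma$ agrees with $\pi$ on $D'$, and $I'$ is $G$-stable. So $I'$ kills all $G$-translates of the smooth vectors of $W$. Hence $I'=I$.

Consider R2 and R3. Let $u\in\cU(\f d'_\C)$. The densities $\beta(uv,v')$ all vanish at $gx_0$ if and only if $\Ad(g^{-1})u\in I'$. By lemma \ref{basic}, they all vanish identically if and only if $u\in I$.

A polynomial map $F:X\to\cU(\f d'_\C)$ defines an element $\widetilde F\in\cU(\f d'_\C)$, by replacing polynomials on $X$ with central elements from $\cU(\f a_\C)$. Modulo the relations $z=d\chi(z)$, $z\in\f z$, this is well defined and respects products and $*$. As $A$ acts on $W$ by $x_0$, we conclude that
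\begin{equation}\label{sections}
\widetilde F\in I\iff F(gx_0)\in\Ad(g)I'\ \text{ for all }g\in G.
\end{equation}
Now let $\sum u_i^*u_i\in I'$.

In R3, take a polynomial section $s:X\to U$ and put $F_i(x)=\Ad(s(x))u_i$. By (\ref{sections}), $\sum\widetilde F_i^*\widetilde F_i\in I$. So $\widetilde F_i\in I$, and hence $u_i\in I'$.

In R2, $L$ acts on $\f u$ through a compact group $\overline L$, which is transitive on $O$. Choose a finite-dimensional $\overline L$-stable space $M$ containing the $u_i$, with an invariant Hermitian form and an orthonormal basis $e_j$. Define an equivariant linear map $b$ on $\operatorname{End}M=M\otimes\overline M$ by $b(u\otimes\overline{u'})=u'^*u$.

Let $\tau$ be the average of the positive operator $\sum u_i\otimes\overline{u_i}$ over the stabilizer of $x_0$ in $\overline L$. Then $b(\tau)\in I'$, and the range of $\tau$ contains the $u_i$. Put $F_j(lx_0)=l\tau^{1/2}l^{-1}e_j$. These functions on $O$ are $\overline L$-finite, so they are restrictions of polynomials. We have $\sum F_j^*F_j(lx_0)=\Ad(l)b(\tau)$. As before, $F_j(x_0)\in I'$. These vectors span the range of $\tau$.
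\end{proof}

\section{Proofs of the main results}

\subsection{Admissibility}

Let $\f g^\natural$ be the ideal of $\f g$ generated by $\f l$.

\begin{theorem}[Admissibility]\label{adm}
Let $\pi$ be an irreducible pair. Suppose that $\rho_\pi(\exp tY)$ grows at most polynomially for every nilpotent $Y\in\f g^\natural$. Then $\pi$ is admissible.
\end{theorem}

The hypothesis holds when $\pi$ has moderate growth. If $G$ has no rotations, then $\f g^\natural\subset\f l+\f u_e$, and it holds for every $\pi$ by lemma \ref{dist}. So the theorem contains result \ref{r2}.

\begin{proof}
We prove the statement for all stages with trivial $p$, by induction on $\dim G/Z$. Put $\f u^\natural=\f g^\natural\cap\f u$.

\emph{Case 1: $\f u^\natural\not\subset\f z$.} Choose a step as in R1, with $\f u^\natural$ in place of $\f u_e$. If it is abelian, we are in the polynomial case and lemma \ref{orbit} applies. We have $\f h^\natural\subset\f g^\natural$, and a preimage in $\f h$ of a nilpotent element of the child is nilpotent. By part 3 of theorem \ref{reduction}, the reduction $\sigma$ satisfies the hypothesis. So $\sigma$ is admissible, and hence so is $\pi$.

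\emph{Case 2: $\f u^\natural\subset\f z$.} By complete reducibility $[\f l,\f u]=0$. The children given by R2--R4 have the same property. For them the hypothesis is automatic by lemma \ref{dist}. A leaf is covered by proposition \ref{leaf}. For R3 and R4, theorem \ref{reduction} applies directly.

In R2, the group $G$ acts on $\f a$ through a finite group. By lemma \ref{basic}, $\Ann_{\f a}\pi$ has finite codimension. So $\pi|_A$ is an exponential polynomial with values in a finite-dimensional space of operators. By (\ref{growthA}) its exponents are imaginary. We are therefore in the polynomial case, and lemma \ref{orbit} and theorem \ref{reduction} finish the proof.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{exist}
Let $\sigma$ be an irreducible admissible $p$-moderate Banach representation of a child in the tree. Then the parent has an irreducible admissible $p$-moderate Banach representation which leads to this child, and whose reduction is related to $\sigma$. If $\sigma$ has moderate growth, so does this representation.
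\end{proposition}

\begin{proof}
Let $W$ be the space of $\sigma$. By lemma \ref{basic}, the norm closure of the operators $\sigma(f)$, with $f$ continuous of compact support, contains an idempotent $e=w\otimes w'$ of rank one.

We will construct a Banach representation $(\pi_0,E_0)$ with the required growth, and an idempotent $v\otimes\xi\in\B(\pi_0)$ of rank one. Let $E_1$ be the closed span of the orbit of $v$, and let $E_2\subset E_1$ be the subspace killed by all translates of $\xi$. If $u\in E_1\setminus E_2$, then $v\in\B(\pi_0)u$. So the representation $\pi$ on $E_1/E_2$ is irreducible and admissible.

\emph{Case 1: a Heisenberg step.} Take $\pi_0(nh)=\omega(nh)\otimes\sigma(h)$ on the projective tensor product. Write $g=nh$ with $n\in\exp\f w$. Then $\|h\|\le C\|g\|^N$. Also $|p(h)|\le C(1+|p(g)|)$: in R1 because $N\subset\ker p$, and in R4 because $dp(\f n)\cap dp(\f c)=0$. This gives the growth.

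The idempotent $P$ projects onto $\gamma\otimes W$. By (\ref{heis}), $(1\otimes e)P\in\B(\pi_0)$. The reduction of $\pi$ has the coefficient $m_{w,w'}$.

\emph{Case 2: an abelian step.} Choose $\rho(g)=\|g\|^Ne^{c|p(g)|}$ with $\rho_\sigma\le C\rho$ on $H$. Consider the continuous maps $u:G\to W$ with $u(gh)=\sigma(h)^{-1}u(g)$ and with compact support modulo $H$. Let $E_0$ be their completion in the norm $\sup\|u(g)\|/\rho(g)$. Left translation by $g$ has norm at most $\rho(g)$.

The operator $f(\pi_0)$ is multiplication by $f|_O$. So $\B(\pi_0)$ contains the multiplications by $C_c(O)$. Hence it contains all operators $\int\kappa(g,\cdot)\pi_0(g)dg$ with $\kappa\in C_c(G\times O)$.

Define $R_0:W\to E_0$ and $Q_0:E_0\to W$ by
$$(R_0w_1)(s(x))=\varphi(x)w_1,\qquad Q_0u=\int\varphi(y)u(s(y))\nu(y),$$
where $R_0w_1$ vanishes outside $s(\Omega)H$. Then $Q_0R_0=1$. For $f\in C_c(H)$, the substitution $g=s(x)hs(y)^{-1}$ shows that $R_0\sigma(f)Q_0$ is an operator of the above form. Hence $v\otimes\xi=R_0eQ_0\in\B(\pi_0)$.

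We have $\xi(f(\pi_0)v)=\int f\varphi^2\nu$, so $\pi$ is concentrated on $O$. Let $k$ be as in lemma \ref{kernel}. Then $v_1=\pi_0(k)v$ is a continuous section, and $\xi_1=\xi\circ\pi_0(k)$ is given by a continuous density with values in the dual bundle. So $\beta(hv_1,\xi_1)$ is the pointwise pairing, and $B(hv_1,\xi_1)=\la\sigma(h)v_1(1),\xi_1(1)\ra$. This is a coefficient of $\sigma$, and it is nonzero when $k$ is close to $\delta_1$.
\end{proof}

\subsection{Classification}

Let $\pi$ be an admissible irreducible pair of some stage of the tree. By corollary \ref{conc} and theorem \ref{reduction}, we can reduce it repeatedly until we reach a leaf. Proposition \ref{leaf} then gives an irreducible Harish-Chandra module. Denote by $\mathbf t(\pi)$ the leaf together with this module.

\begin{theorem}[Classification]\label{class}
Two irreducible admissible Banach representations $\pi_1,\pi_2$ of $G$ are Naimark equivalent if and only if $\mathbf t(\pi_1)=\mathbf t(\pi_2)$. The values of $\mathbf t$ on such representations are exactly the parameters of $G$.
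\end{theorem}

\begin{proof}
By theorem \ref{reduction} and proposition \ref{leaf}, two admissible irreducible pairs of any stage are related if and only if they have the same $\mathbf t$. Together with lemma \ref{naimark} this proves the first statement.

Let us show that $\mathbf t(\pi)$ is a parameter. By lemma \ref{dist}, at the root
$$\rho_\pi(\exp tY)\le Ce^{C|t|^{1/2}}\quad\text{for every nilpotent }Y\in\ker dp.$$
This property survives the steps R1, by part 3 of theorem \ref{reduction}. Consider the first stage with $U_e=1$. There part 2 of lemma \ref{dist} gives the bound on $D$ required in theorem \ref{real}. So the annihilator in $\cU(\f d_\C)$ is real. By proposition \ref{descent} it is still real at the leaf.

At the leaf, its zero set is the Zariski closure of the image of $\mathbb O(V)$ in $\f d_\C^*$. This image is an orbit, so it is open in its closure. The imaginary points are Zariski dense in the closure, so the image contains one of them.

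Conversely, take a parameter. Proposition \ref{leaf} realizes it at the leaf by a $p$-moderate representation. Proposition \ref{exist} carries this up the tree to the root, without changing $\mathbf t$.
\end{proof}

\begin{corollary}\label{twist}
Let $G$ be connected and without rotations, and let $\pi$ be a completely irreducible Banach representation. There is a positive character $\alpha$ of $G$ such that $\pi\otimes\alpha^{-1}$ is Naimark equivalent to an irreducible representation of moderate growth. If $G$ is unipotent, this representation can be taken unitary.
\end{corollary}

\begin{proof}
By theorem \ref{adm}, $\pi$ is admissible. The homomorphism $p=p_G$ takes values in the group $\R^d$ of translations. At the leaf of $\pi$ choose $\lambda\in\mathbb O(V)$ imaginary on $\f d$. Write $\operatorname{Re}\lambda=\mu\circ dp$ with $\mu\in(\R^d)^*$. If the last step is R4, we may take $\mu=0$ on $dp(\f n)$.

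The character $\alpha=e^{\mu\circ p}$ is trivial on all the subgroups $A$ and $N$ used along the path. So twisting by $\alpha^{-1}$ commutes with each reduction, up to passing to a related pair. After this twist $\lambda$ is imaginary. Propositions \ref{leaf} and \ref{exist} then give a representation of moderate growth with the same parameter.

If $G$ is unipotent, the module at the leaf is now a unitary character. Go up the tree by unitary induction and by tensoring with $\omega$. By Mackey's theory the results are irreducible. At each stage they have the coefficients prescribed by (\ref{ind}) and (\ref{heis}). So at the root we obtain a unitary representation related to $\pi\otimes\alpha^{-1}$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Smoothing kernels}

\begin{lemma}\label{kernel}
In both cases of section \ref{red} there is an approximate identity of probability measures $k$ on $S$, invariant under inversion, with the following property. In the polynomial case, $k$ is smooth with compact support. In the Gevrey case, for every $c$ the map $g\mapsto\delta_g*k$ extends to a holomorphic map $S_\C\to L^1(S,e^{c|g|})$.

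In particular $\pi(k)$ maps $E$ continuously to $\cV$, its transpose $\pi'(k)$ maps $E'$ continuously to $\cV'$, and $\pi(k)\to1$ strongly.
\end{lemma}

\begin{proof}
It suffices to find $k_0$ with all the properties except symmetry, and to convolve it on the right with its image under inversion. The polynomial case is clear.

In the Gevrey case choose $K_c$-stable complements to $F^{i+1}$ in $F^i$, with invariant Euclidean norms. Write $\log u=\sum Y_i$ accordingly, and put $\Pi(u)=\sum|Y_i|^{2\,m!/i}$. This polynomial is $K_c$-invariant. It is homogeneous when $Y_i$ has weight $i$, and it is positive away from $1$. Define
$$k_0(ul)=c_t\,e^{-t\Pi(u)}f(l)\qquad(u\in U,\ l\in K_c),$$
where $f\ge0$ is a $K_c$-finite function and $c_t$ normalizes the integral.

The left translate of $k_0$ by $u_0l_0$ is $c_te^{-t\Pi(u_0^{-1}u)}f(l_0^{-1}l)$. It is holomorphic in $u_0l_0\in S_\C$. By the Campbell--Hausdorff formula, $\Pi(u_0^{-1}u)-\Pi(u)$ has lower weighted degree in $u$ than $\Pi$. So the translates are dominated by $Ce^{-t\Pi(u)/2}$, locally uniformly on $S_\C$. By lemma \ref{dist} this function is integrable against every $e^{c|g|}$. Finally let $t\to\infty$ and let $f$ concentrate at $1$.
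\end{proof}

\end{document}
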